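\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathbf m}
\newcommand{\OO}{{\rm O}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dg}[1]{\underline{\mathbf{#1}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Theta Series and Central $L$-values]{Theta Series of Genus $2$ and $3$ and the Non-vanishing of Central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for an infinite family of $L$-functions of degree $6$ and one of degree $4$, that the central value vanishes only when the root number is $-1$. The first family comes from the symplectic cusp forms on ${\rm GL}(6)$ of level one and weights $(w,3,1)$. The second comes from the scalar-valued Siegel newforms of genus $2$ and paramodular level $2$ that are not lifts. The proof rests on the linear independence of vector-valued modular forms built from derivatives of theta functions.
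\end{abstract}

\maketitle

\section{Introduction}
Derivatives of theta functions are the most concrete source of vector-valued Siegel modular forms. Cl\'ery, van der Geer and Grushevsky \cite{CvdGG} used gradients of odd theta functions and brackets of even theta constants to generate modules of such forms in genus $2$, and they met many identities on the way. Which identities exist is an arithmetic question. A combination of products of $N$ theta derivatives is a theta series with polynomial coefficients of a lattice of rank $N$. In genus $g$ and rank $N=2g+1$, the Rallis inner product formula ties the vanishing of these series to the central values of $L$-functions of degree $2g$.

One expects that a central value rarely vanishes unless the sign of the functional equation forces it to. Analytic methods give non-vanishing for many members of a family of growing weight, see \cite{Luo} for degree $2$ and \cite{Blomer} for degree $4$. A statement for \emph{every} member was obtained only recently in degree $2$. Jin \cite{Jin} proved Zagier's conjecture that $L(f,k/2)\neq 0$ for all cuspidal eigenforms $f$ on ${\rm SL}(2,\ZZ)$ of weight $k\equiv 0 \bmod 4$; see also \cite{Prop}. These proofs reduce modular forms of half-integral weight modulo $2$.

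In this paper we prove statements of this kind in degrees $6$ and $4$. Our results are the following. In Theorem \ref{degree6} we consider the symplectic cuspidal automorphic representations $\Pi$ of ${\rm GL}(6)$ over $\QQ$ of level one and weights $(w,3,1)$. We show that for all $w$ and all such $\Pi$
$$
L(1/2,\Pi)\neq 0 \quad \Longleftrightarrow \quad \text{the root number of $\Pi$ is $+1$}.
$$
Those with root number $+1$ come from the spherical harmonics invariant under the Weyl group of $E_7$, see \cite{CR}, and their number grows like $w^5$. In Theorem \ref{degree4} we prove the same equivalence for the spinor $L$-function of every scalar-valued newform of genus $2$ and paramodular level $2$ that is not a Saito--Kurokawa lift.

Both results are deduced from the absence of identities between theta derivatives. The simplest instance is Theorem \ref{independence}, which holds in every genus: the products of directional derivatives of $2g+1$ suitable theta functions are linearly independent. We too work modulo $2$, but with Taylor expansions instead of Fourier expansions, and we do not use Hecke operators. We restrict to products of elliptic curves and expand in divided powers. Modulo $2$ a theta function then becomes an exponential, whose frequency depends on the characteristic (Sections \ref{Taylor} and \ref{Reduction}). In rank $7$ the theta lift is a sum of seven theta series. We separate these in Section \ref{Seven} by choosing characteristics for which the unwanted ones vanish modulo $2$. The last three sections give the applications to $L$-functions.

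\begin{remark}
Sections 2--5 use only classical formulas for elliptic theta functions. To pass to $L$-values we use the criterion of Rallis, as completed by Yamana \cite{Yamana}; in rank $3$ it goes back to Waldspurger. To pass to definite orthogonal groups we use the theorems of Ta\"\i bi \cite{Taibi} and R\"osner and Weissauer \cite{RW}, and with them Arthur's classification.
\end{remark}

\begin{remark}
In both families a single weight varies. Our argument does not treat arbitrary infinitesimal characters, nor degree $8$ and higher, where $\ZZ^{2g+1}$ is no longer alone in its genus.
\end{remark}

\section{Preliminaries}
A theta characteristic of genus $g$ is a pair $m=(\mu,\nu)$ of rows in $\{0,1\}^g$. We write it as a word $\alpha_1\cdots\alpha_g$ with $\alpha_j=(\mu_j,\nu_j)$, using the letters
$$
a=(0,0),\qquad b=(0,1),\qquad c=(1,0),\qquad o=(1,1).
$$
Characteristics are added modulo $2$, so $a$ is neutral and $b+c=o$. The parity $|m|\in\{0,1\}$ is that of the number of letters $o$. We call $m$ \emph{degenerate} if it contains $o$ at least twice. Affine independence refers to the affine space $\FF_2^{2g}$.

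For $\tau$ in the Siegel upper half space and a column $z\in\CC^g$ we put
$$
\vartheta_m(\tau,z)=\sum_{r\in\ZZ^g+\mu/2}\exp(\pi i\, r\tau r^t+\pi i\, r\nu^t+rz).
$$
Thus our $z$ is $2\pi i$ times the usual one. A list $\mm=(m_1,\ldots,m_N)$ of characteristics gives two $N\times g$ matrices, again denoted by $\mu$ and $\nu$. For $h\in\CC[x_1,\ldots,x_N]$ and a column $X\in\CC^g$ we define
\begin{align*}
\Theta_{\mm}(h)(\tau,X)&=h(\partial_x)\prod_{i=1}^N\vartheta_{m_i}(\tau,x_iX)\Big|_{x=0}\\
&=\sum_{M\in\ZZ^{N\times g}+\mu/2}h(MX)\,e^{\pi i\,\tr(M\tau M^t+M\nu^t)}.
\end{align*}
Let $\mathcal H_n$ be the space of homogeneous harmonic polynomials of degree $n$. For $h\in\mathcal H_n$ the series $\Theta_{\mm}(h)$ is a modular form of weight ${\rm Sym}^n\otimes\det^{N/2}$ on a congruence subgroup.

Let $\mathfrak S_{\mm}\subset\mathfrak S_N$ be the stabilizer of $\mm$. We say that $h$ is \emph{adapted} to $\mm$ if it is $\mathfrak S_{\mm}$-invariant and has parity $|m_i|$ in each $x_i$. Such an $h$ is determined by the linear form
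$$
\lambda_h(F)=h(\partial_x)\big(x_1^{|m_1|}\cdots x_N^{|m_N|}F(x_1^2,\ldots,x_N^2)\big)\big|_{x=0}
$$
on the $\mathfrak S_{\mm}$-invariant power series $F(u_1,\ldots,u_N)$. This form kills all terms of high degree.

\section{The Taylor Coefficients of the Theta Functions}\label{Taylor}
We begin with genus $1$. For a letter $\alpha$ write
\begin{equation}\label{defw}
\vartheta_\alpha(\tau,x)=t_\alpha\,x^{|\alpha|}\phi_\alpha(x^2),\qquad
\log\phi_\alpha(u)=\sum_{n\geq1}\frac{w_{\alpha,n}}{2n(2n-1)}\,u^n .
\end{equation}
Put $e_\alpha=w_{\alpha,1}$ for $\alpha=a,b,c$, and
$$
e_o=e_a+e_b+e_c,\qquad s=e_ae_b+e_ae_c+e_be_c .
$$
We need some classical facts, cf.\ \cite[Ch.~XXI--XXII]{WW}. First,
\begin{equation}\label{constants}
t_a^4=4(e_c-e_b),\quad t_b^4=4(e_c-e_a),\quad t_c^4=4(e_a-e_b),\quad t_o=\tfrac{i}{2}\,t_at_bt_c .
\end{equation}
The functions $e_a,e_b,e_c$ are algebraically independent over $\CC$. Indeed, their differences generate the ring of modular forms of level $2$, and $4e_o$ is the quasi-modular Eisenstein series $E_2$, which is transcendental over that ring.

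Next, let $\{\alpha,\beta,\gamma\}=\{a,b,c\}$, $\delta=e_\alpha-e_\beta$ and $\delta'=e_\alpha-e_\gamma$. Then
$$
\partial_x^2\log\vartheta_\alpha=\sum_{n\geq1}w_{\alpha,n}x^{2n-2}=e_\alpha-\delta\delta'\,S(x),
$$
where $S(x)=\delta^{-1}{\rm sn}^2(\sqrt\delta\,x)=x^2+\cdots$ and the square of the modulus is $\delta'/\delta$. Finally, we have the duplication formulas
\begin{equation}\label{duplication}
S(2x)=\frac{4S(1-\delta S)(1-\delta'S)}{(1-\delta\delta'S^2)^2},\qquad
\phi_o(4u)=(\phi_a\phi_b\phi_c\phi_o)(u).
\end{equation}

\begin{lemma}\label{wlemma}
The $w_{\alpha,n}$ lie in $\ZZ_{(2)}[e_a,e_b,e_c]$. They satisfy
$$
\sum_{\alpha}w_{\alpha,n}\equiv0\bmod4,\qquad
w_{\alpha,1}\equiv e_\alpha\bmod 2,\qquad w_{\alpha,2}\equiv e_\alpha^2+s\bmod2 .
$$
For $\alpha\neq o$ we have $w_{\alpha,2}=-\delta\delta'$ and $w_{\alpha,3}=\delta\delta'(\delta+\delta')/3$.
\end{lemma}
\begin{proof}
Write $S=\sum S_nx^{2n}$. For $n\geq2$ the first formula in (\ref{duplication}) expresses $(4^{n-1}-1)S_n$ as an integral polynomial in $\delta,\delta',S_1,\ldots,S_{n-1}$. In particular $3S_2=-\delta-\delta'$. Since $\delta\delta'\equiv e_\alpha^2+s \bmod 2$, this settles the letters $a,b,c$. The second formula says that $\sum_\alpha w_{\alpha,n}=4^nw_{o,n}$, and this gives the remaining assertions.
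\end{proof}

In genus $g$ we now take $\tau={\rm diag}(\tau_1,\ldots,\tau_g)$ and $X=(1,\ldots,1)^t$. For $m=\alpha_1\cdots\alpha_g$ we let $t_m$ and $\phi_m$ be the products of the $t_{\alpha_j}$ and of the $\phi_{\alpha_j}$, and $w_{m,n}$ the sum of the $w_{\alpha_j,n}$, where the $j$th term is evaluated at $\tau_j$. For adapted $h$ we get
\begin{equation}\label{diagonal}
\Theta_{\mm}(h)=t_{m_1}\cdots t_{m_N}\,\lambda_h(D_{\mm}\Phi_{\mm}),\qquad
\Phi_{\mm}=\prod_i\phi_{m_i}(u_i),\quad D_{\mm}=\prod_iu_i^{d_i}.
\end{equation}
Here $2d_i+|m_i|$ is the number of letters $o$ in $m_i$. So for $g\leq3$ the monomial $D_{\mm}$ is the product of the $u_i$ with degenerate $m_i$.

Extend the $2$-adic valuation $v$ of $\QQ$ to $\CC$, and let $\Bbbk$ be the residue field. On the polynomials over $\CC$ in the $3g$ independent functions $e_a(\tau_j),e_b(\tau_j),e_c(\tau_j)$ we define $v$ as the minimum over the coefficients. We then extend $v$ to an algebraic closure of their fraction field. From now on a bar and the sign $\equiv$, when applied to these functions, refer to the residue field of $v$. By (\ref{constants}) we have
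\begin{equation}\label{sameval}
v(t_m)=g/2\qquad\text{for every characteristic $m$.}
\end{equation}
The $\bar w_{m,n}$ are polynomials over $\FF_2$ in $3g$ variables that are independent over $\Bbbk$. By Lemma \ref{wlemma} they are affine functions of $m$. We call the linear form $\xi_m=\bar w_{m,1}$ the \emph{frequency} of $m$, and we let $\sigma$ be the reduction of $\sum_js(\tau_j)$.

\begin{lemma}\label{frequencies}
Let $m_1,\ldots,m_r$ be affinely independent.
\begin{enumerate}
\item[i)] The frequencies $\xi_{m_i}$ are linearly independent.
\item[ii)] If $r=2g$ and $\ell$ is a linear form, then the $\xi_{m_i}$ and $\sigma+\ell^2$ are algebraically independent over $\Bbbk$.
\end{enumerate}
\end{lemma}
\begin{proof}
The affine map $m\mapsto\xi_m$ is injective. For each $j$ the three coefficients of $\xi_m$ belonging to $\tau_j$ add up to $1$. This proves i).

If ii) failed, the differential $d(\sigma+\ell^2)=d\sigma$ would lie at every point in the span of the $d\xi_{m_i}$. But the values of $d\sigma$ fill the $2g$-dimensional space of forms in which each such triple of coefficients adds up to $0$. The two spaces would coincide, which is impossible.
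\end{proof}

\section{Reduction Modulo $2$}\label{Reduction}
Given variables $y_i$ we write $y^{[\beta]}=\prod_iy_i^{\beta_i}/\beta_i!$. A series $\sum c_\beta y^{[\beta]}$ is called \emph{integral} if all $v(c_\beta)\geq0$, and congruences are taken coefficient by coefficient. The integral series form a ring. If $F$ is integral without constant term, then so is $F^r/r!$ for $r\geq1$. Hence $F^2\equiv0$, the series $\exp F$ is integral, and its reduction depends only on that of $F$.

We call $\lambda_h$ integral if the complex numbers $\lambda_h(y^{[\beta]})$ have $v\geq0$, and we write $\lambda_h\equiv0$ if they have $v>0$. Almost all of these numbers are zero.

For a characteristic $m$ that occurs $r$ times in $\mm$, let $y_{m,1},\ldots,y_{m,r}$ be \emph{one half} of the elementary symmetric functions of the $u_i$ with $m_i=m$. The $\mathfrak S_{\mm}$-invariant series are the series in these $N$ variables, which we call the \emph{standard coordinates}.

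\begin{proposition}\label{exponential}
In the standard coordinates $\Phi_{\mm}$ is integral and
$$
\Phi_{\mm}\equiv\exp\Big(\sum_{m,k}w_{m,k}\,y_{m,k}\Big).
$$
If the $N$ polynomials $\bar w_{m,k}$ occurring here are algebraically independent over $\Bbbk$, and $\lambda_h$ is integral, then $\lambda_h(\Phi_{\mm})\equiv0$ implies $\lambda_h\equiv0$.
\end{proposition}
\begin{proof}
Fix $m$ and let $p_n$ be the $n$th power sum of the $u_i$ with $m_i=m$. Waring's formula reads
$$
\frac{p_n}{n}=\sum_{\beta_1+2\beta_2+\cdots+r\beta_r=n}\pm\,(|\beta|-1)!\;2^{|\beta|}\,y_m^{[\beta]},\qquad |\beta|=\sum_k\beta_k.
$$
By (\ref{defw}) the coefficient of $y_m^{[\beta]}$ in $\log\Phi_{\mm}$ is $\pm(|\beta|-1)!\,2^{|\beta|-1}w_{m,n}/(2n-1)$. It is integral, and it is $\equiv0$ unless $|\beta|=1$. This proves the congruence. It follows that $\lambda_h(\Phi_{\mm})$ reduces to the polynomial in the $\bar w_{m,k}$ whose coefficients are the reductions of the $\lambda_h(y^{[\beta]})$.
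\end{proof}

\begin{theorem}\label{independence}
Let $\mm$ consist of $2g+1$ affinely independent non-degenerate characteristics of genus $g$. Then $\Theta_{\mm}(h)\neq0$ for every non-zero $h$ adapted to $\mm$. In other words, the products
$$
\prod_{i=1}^{2g+1}\partial_X^{k_i}\vartheta_{m_i}(\tau,0),\qquad k_i\equiv|m_i|\bmod2,
$$
of derivatives in the direction $X$ are linearly independent over $\CC$.
\end{theorem}
\begin{proof}
Scale $h$ so that $\lambda_h$ is integral and $\not\equiv0$. Since $D_{\mm}=1$, the claim follows from (\ref{diagonal}), Lemma \ref{frequencies} and Proposition \ref{exponential}.
\end{proof}

\begin{example}
Take five of the six odd characteristics of genus $2$. The adapted harmonic polynomials of degree $2r+5$ give $\binom{r+3}{3}$ independent modular forms of weight ${\rm Sym}^{2r+5}\otimes\det^{5/2}$. For $r=0$ we find the product of five gradients, written ${\rm Sym}^5(G_1,\ldots,G_5)$ in \cite{CvdGG}.
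\end{example}

\begin{proposition}\label{genus2}
Let $\mm=(aa,aa,aa,ba,ab)$ or $(aa,aa,aa,ba,ao)$. Then $\Theta_{\mm}(h)\neq0$ for every non-zero $h$ adapted to $\mm$.
\end{proposition}
\begin{proof}
As before, it suffices to show that the three frequencies, $\bar w_{aa,2}$ and $\bar w_{aa,3}$ are algebraically independent. Let $\delta_j,\delta_j'$ be the reductions of $e_a-e_b$ and $e_a-e_c$ at $\tau_j$. The frequencies are $\xi_{aa}$, $\xi_{aa}+f_1$ and $\xi_{aa}+f_2$. Here $f_1=\delta_1$, while $f_2$ is $\delta_2$ for the first list and $\delta_2+\delta_2'$ for the second. With $q_j=\delta_j\delta_j'$, the elements $\xi_{aa},f_1,f_2,q_1,q_2$ are algebraically independent. Lemma \ref{wlemma} gives
$$
\bar w_{aa,2}=q_1+q_2,\qquad \bar w_{aa,3}=f_1q_1+f_2q_2+q_1^2/f_1+\epsilon\,q_2^2/f_2,
$$
with $\epsilon=1$ for the first list and $\epsilon=0$ for the second. The Jacobian determinant with respect to $q_1,q_2$ is $f_1+f_2\neq0$.
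\end{proof}

In genus $3$ we shall also meet a list whose frequencies are dependent. It requires other coordinates.

\begin{proposition}\label{sextuple}
Let $\mm=(n_0,\ldots,n_6)$ be a list of genus $3$ such that $n_0,\ldots,n_5$ are affinely independent and $n_1+\cdots+n_6=0$. Use the coordinates $y_0,\ldots,y_5,\eta$ given by
$$
u_0=2y_0,\qquad u_j=\eta+2y_j\quad(1\leq j\leq5),\qquad u_6=\eta .
$$
Then $\Phi_{\mm}$ is integral. If $\lambda_h$ is integral and $\lambda_h(\Phi_{\mm})\equiv\lambda_h(\eta\,\Phi_{\mm})\equiv0$, then $\lambda_h\equiv0$.
\end{proposition}
\begin{proof}
Put $\omega_r=\frac12\sum_{j=1}^6w_{n_j,r}$. In each of the three positions the letters of $n_1,\ldots,n_6$ have sum zero. So they consist either of three pairs of equal letters, or of $a,b,c,o$ and one such pair. By Lemma \ref{wlemma} the $\omega_r$ are integral, and $\bar\omega_2-\sigma$ is the square of a linear form. By Lemma \ref{frequencies} the elements
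$$
\xi_{n_0},\ldots,\xi_{n_5}\quad\text{and}\quad\kappa=\bar\omega_1^2+\bar\omega_2
$$
are therefore algebraically independent. We have
$$
\log\phi_m(\eta+2y)=\sum_{r\geq1}\frac{(r-1)!\,w_{m,r}}{2(2r-1)}\sum_{k=0}^r2^k\,y^{[k]}\eta^{[r-k]}.
$$
The terms with $k\geq2$ are $\equiv0$, and so are those with $k=1$ and $r\geq3$. Summed over $m=n_1,\ldots,n_6$, the terms with $k=0$ give $(r-1)!\,\omega_r\eta^{[r]}/(2r-1)$, which is $\equiv 0$ for $r\geq3$. Thus $\log\Phi_{\mm}$ is integral and
$$
\log\Phi_{\mm}\equiv\sum_{j=0}^5w_{n_j,1}y_j+(\omega_1+B)\,\eta+\omega_2\,\eta^{[2]},\qquad B=\sum_{j=1}^5w_{n_j,2}\,y_j .
$$
Since $B^2\equiv0$ and $\eta\,\eta^{[2l]}\equiv\eta^{[2l+1]}$, we find
\begin{align*}
\exp\big((\omega_1+B)\eta\big)&\equiv\big(1+(\omega_1+B)\eta\big)\sum_l\omega_1^{2l}\eta^{[2l]},\\
\exp\big(\omega_2\eta^{[2]}\big)&\equiv\sum_l\omega_2^l\eta^{[2l]}.
\end{align*}
Using $\binom{2l}{2i}\equiv\binom li$ we conclude that
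$$
\Phi_{\mm}\equiv E+(\omega_1+B)\,\eta E,\qquad E=\sum_{\beta,l}\xi^\beta\kappa^l\,y^{[\beta]}\eta^{[2l]},
$$
where $\xi^\beta=\prod_{j=0}^5\xi_{n_j}^{\beta_j}$. As $\eta^2\equiv0$ we have $\eta\Phi_{\mm}\equiv\eta E$. So $\lambda_h(\eta\Phi_{\mm})\equiv0$ shows that $\lambda_h$ is $\equiv0$ on all $y^{[\beta]}\eta^{[2l+1]}$. Then $\lambda_h(E)\equiv\lambda_h(\Phi_{\mm})\equiv0$, and this gives the same on all $y^{[\beta]}\eta^{[2l]}$.
\end{proof}

\section{Seven Theta Series of Genus $3$}\label{Seven}
For characteristics $n_0,\ldots,n_6$ of genus $3$ and distinct $i,j\in\{1,\ldots,6\}$ put $n_{ij}=n_0+n_i+n_j$. We call $(n_0,\ldots,n_6)$ a \emph{configuration} if
\begin{enumerate}
\item[i)] $n_0,\ldots,n_5$ are affinely independent and $n_1+\cdots+n_6=0$;
\item[ii)] among the $n_i$ and $n_{ij}$ the odd ones are $n_1,n_2,n_4,n_5,n_{13},n_{15},n_{23},n_{25}$.
\end{enumerate}
The parities in ii) are chosen to suit representations unramified at $2$, see Section \ref{Six}. A configuration gives seven lists of length $7$:
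$$
\mm_0=(n_0,\ldots,n_6),\qquad \mm_i=\big((n_{ij})_{j\neq i},\,n_i,\,n_i\big)\quad(1\leq i\leq6).
$$
For $i\geq1$ the six different entries of $\mm_i$ are the translates by $n_0+n_i$ of the $n_j$ with $0\leq j\leq6$, $j\neq i$. Hence they are affinely independent. Note that being adapted to $\mm_i$ means the same for all configurations, and that the form $\lambda_h$ does not depend on the configuration either.

Table \ref{table} lists eight configurations. Its lower part is obtained from the upper part by addition, and i) and ii) are checked by inspection.

\begin{table}[ht]
\begin{footnotesize}
$$
\begin{array}{|c|cccccccc|}
\hline
&{\rm I}&{\rm II}&{\rm III}&{\rm IV}&{\rm V}&{\rm VI}&{\rm VII}&{\rm VIII}\\
\hline
n_0&\dg{coo}&\dg{coo}&\dg{coo}&\dg{coo}&\dg{ooa}&\dg{ooa}&aaa&cca\\
n_1&cco&aao&aao&cco&coa&oca&boa&coa\\
n_2&\dg{ooo}&bbo&bbo&\dg{ooo}&oca&coa&bob&oca\\
n_3&ccb&aab&aab&\dg{oob}&ccc&ccc&cba&ccc\\
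n_4&coa&oca&coa&coa&ocb&ocb&oba&ocb\\
n_5&aao&bao&bao&aao&aao&aao&coa&aao\\
n_6&bac&\dg{ooc}&ccc&abc&aba&aba&\dg{oob}&aba\\
\hline
n_{12}&\dg{oco}&\dg{oco}&\dg{oco}&\dg{oco}&cca&cca&aab&\dg{ooa}\\
n_{13}&cob&cob&cob&ocb&occ&coc&oca&coc\\
n_{14}&cca&bba&aaa&cca&ccb&\dg{oob}&cca&\dg{oob}\\
n_{15}&abo&\dg{ooo}&\dg{ooo}&abo&bao&abo&oaa&abo\\
n_{16}&bbc&bac&abc&aac&bba&aaa&cab&aaa\\
n_{23}&ocb&ocb&ocb&cob&coc&occ&ocb&occ\\
n_{24}&\dg{ooa}&aaa&bba&\dg{ooa}&\dg{oob}&ccb&ccb&ccb\\
n_{25}&bao&cco&cco&bao&abo&bao&oab&bao\\
n_{26}&aac&abc&bac&bbc&aaa&bba&caa&bba\\
n_{34}&ccc&bbc&aac&\dg{ooc}&\dg{coo}&\dg{coo}&baa&\dg{oco}\\
n_{35}&abb&\dg{oob}&\dg{oob}&bab&bbb&bbb&aca&aab\\
n_{36}&bba&baa&aba&bba&bac&bac&bcb&abc\\
n_{45}&aaa&aba&baa&aaa&abc&abc&bca&bac\\
n_{46}&bab&ccb&ccb&abb&aab&aab&acb&bbb\\
n_{56}&\dg{ooc}&aac&bbc&ccc&\dg{oco}&\dg{oco}&bab&\dg{coo}\\
\hline
\end{array}
$$
\end{footnotesize}
\caption{Eight configurations. The degenerate characteristics are underlined.}\label{table}
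\end{table}

\begin{proposition}\label{genus3}
Let $h_0,\ldots,h_6$ be polynomials with $h_i$ adapted to $\mm_i$. Suppose that for every configuration there are signs such that
$$
\sum_{i=0}^6\pm\,\Theta_{\mm_i}(h_i)=0 .
$$
Then all $h_i$ are zero.
\end{proposition}
\begin{proof}
We use the coordinates of Proposition \ref{sextuple} for $\mm_0$ and the standard coordinates for the other lists. Assume that some $h_i$ is non-zero. After multiplying by a common constant, all $\lambda_i=\lambda_{h_i}$ are integral and one of them is $\not\equiv0$. By (\ref{diagonal}) and (\ref{sameval}) each configuration gives a relation
\begin{equation}\label{relation}
\sum_{i=0}^6c_i\,\lambda_i(D_{\mm_i}\Phi_{\mm_i})=0\qquad\text{with all } v(c_i)=0 .
\end{equation}
All its terms are integral.

Let $i\geq1$. The variable belonging to a simple entry of $\mm_i$ is twice a standard coordinate, and so is the product of the two variables belonging to the double entry. Hence the $i$th term of (\ref{relation}) is $\equiv0$ if $\mm_i$ has a degenerate entry. If it has none, then $D_{\mm_i}=1$, and by Lemma \ref{frequencies} and Proposition \ref{exponential} the term is $\equiv0$ only if $\lambda_i\equiv0$. The term with $i=0$ is $\equiv0$ if $n_0$ is degenerate, because $u_0=2y_0$.

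Thus a degenerate $n_i$ removes the $i$th term from the reduction of (\ref{relation}), and a degenerate $n_{ij}$ removes the $i$th and the $j$th. We go through the first six configurations in order.
$$
\begin{array}{|c|l|l|c|}
\hline
&\text{degenerate}&\text{terms removed}&\text{conclusion}\\
\hline
{\rm I}&n_0,\ n_{12},\ n_{24},\ n_{56}&0,1,2,4,5,6&\lambda_3\equiv0\\
{\rm II}&n_0,\ n_{12},\ n_{35},\ n_6&0,1,2,3,5,6&\lambda_4\equiv0\\
{\rm III}&n_0,\ n_{12},\ n_{35}&0,1,2,3,5&\lambda_6\equiv0\\
{\rm IV}&n_0,\ n_{12}&0,1,2&\lambda_5\equiv0\\
{\rm V}&n_0,\ n_{24}&0,2,4&\lambda_1\equiv0\\
{\rm VI}&n_0&0&\lambda_2\equiv0\\
\hline
\end{array}
$$
In each line exactly one term is neither removed nor already known to be $\equiv0$, and Table \ref{table} shows that its list has no degenerate entry. This justifies the last column.

Only $\lambda_0$ is left. We have $D_{\mm_0}=u_6=\eta$ in configuration VII and $D_{\mm_0}=1$ in configuration VIII. We now apply the last step of the proof of Proposition \ref{sextuple}. Configuration VII shows that $\lambda_0$ is $\equiv0$ on all $y^{[\beta]}\eta^{[2l+1]}$. Given this, configuration VIII shows the same for all $y^{[\beta]}\eta^{[2l]}$. So every $\lambda_i$ is $\equiv0$, a contradiction.
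\end{proof}

\section{Theta Lifts}\label{Lifts}
Let $g=2$ or $3$ and $N=2g+1$, and let $\OO_N$ be the orthogonal group of $x_1^2+\cdots+x_N^2$ over $\QQ$. Put $W=\OO_N(\ZZ)$ and $K=\OO_N(\ZZ_2)$, and let $K[2]$ be the kernel of reduction modulo $2$ on $K$. For $1+2Y\in K[2]$ we have $Y+Y^t+2YY^t=0$, and hence
\begin{equation}\label{Y}
Y_{il}\equiv Y_{li},\qquad\sum_{l\neq i}Y_{il}\equiv0\pmod2 .
\end{equation}

For $\mu,\nu\in\ZZ_2^{N\times g}$ let $\varphi_{\mu,\nu}$ be the function on $\QQ_2^{N\times g}$ that equals $e^{\pi i\,\tr(M\nu^t)}$ on $\ZZ_2^{N\times g}+\mu/2$ and vanishes elsewhere. Here the trace is read in $\frac12\ZZ_2/2\ZZ_2=\frac12\ZZ/2\ZZ$. Under the action $(k\varphi)(M)=\varphi(k^{-1}M)$ of $K$ we have $k\varphi_{\mu,\nu}=\varphi_{k\mu,k\nu}$. Changing $\mu,\nu$ by even matrices changes $\varphi_{\mu,\nu}$ at most by a sign.

A list $\mm$ thus gives a function $\varphi_{\mm}$ with $k\varphi_{\mm}=\pm\varphi_{k\mm}$. The entries of $k\mm$ are the images of the rows of $k$ under
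$$
Z:\FF_2^N\to\FF_2^{2g},\qquad Z(x)=\sum_ix_im_i .
$$
The group $J=K[2]\,\mathfrak S_{\mm}$ acts on $\varphi_{\mm}$ by a quadratic character $\chi$. It is trivial on $\mathfrak S_{\mm}$, and
\begin{equation}\label{chi}
\chi(1+2Y)=(-1)^{\tr(\mu^tY\nu)} .
\end{equation}
In particular, changing the sign of the $i$th coordinate acts by $(-1)^{|m_i|}$.

\begin{lemma}\label{samechi}
The list $\mm_6$ gives the same pair $(J,\chi)$ for all configurations.
\end{lemma}
\begin{proof}
The group $\mathfrak S_{\mm_6}$ is generated by $(67)$. The exponent in (\ref{chi}) is obtained from the quadratic form $Q(x)=|Z(x)|$ by substituting $Y_{il}$ for $x_ix_l$. The map $Z$ sends the vectors of odd weight to the affine span of $n_0,\ldots,n_5$. On this span the parity is a polynomial of degree $\leq2$, so it is determined by condition ii). Hence the forms $Q$ of two configurations agree on the vectors of odd weight. A quadratic form that vanishes on the vectors of weight $1$ and $3$ is a sum of forms $x_i\sum_{l\neq i}x_l$, and these contribute nothing by (\ref{Y}).
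\end{proof}

We say that an automorphic form $f$ on $\OO_N$ \emph{lifts to genus $g$} if
\begin{equation}\label{integral}
\int_{\OO_N(\QQ)\backslash\OO_N(\mathbb A)}f(x)\sum_{M\in\QQ^{N\times g}}\varphi(x^{-1}M)\,dx
\end{equation}
is non-zero for some Schwartz function $\varphi$ on $\mathbb A^{N\times g}$.

\begin{theorem}\label{lift}
Let $\mm$ be one of the two lists in Proposition \ref{genus2}, or the list $\mm_6$ of a configuration. Let $f$ be a non-zero automorphic form on $\OO_N$ that is $\mathcal H_n$-isotypic under $\OO_N(\RR)$ for some $n$, is invariant under $\OO_N(\ZZ_p)$ for odd $p$, and transforms by $\chi$ under $J$. Then $f$ lifts to genus $g$.
\end{theorem}
\begin{proof}
The lattice $\ZZ^N$ is alone in its genus, so $f$ may be viewed as a function on $W\backslash(\OO_N(\RR)\times K)$. For a suitable $h\in\mathcal H_n$ the function
$$
H:K\to\mathcal H_n,\qquad H(k)=\int_{\OO_N(\RR)}f(x,k)\,(x\cdot h)\,dx
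$$
is non-zero. It satisfies $H(\gamma kj)=\chi(j)\,\gamma\cdot H(k)$ for $\gamma\in W$ and $j\in J$. The sign changes and the permutations in $\mathfrak S_{k\mm}$ lie in $W\cap kJk^{-1}$. Such an element $\gamma$ acts on both $H(k)$ and $k\varphi_{\mm}$ by $\chi(k^{-1}\gamma k)$. Therefore $H(k)$ is adapted to $k\mm$.

Take for $\varphi$ the product of $h(MX)e^{\pi i\,\tr(M\tau M^t)}$ at infinity, of $\varphi_{\mm}$ at $2$, and of the characteristic functions of $\ZZ_p^{N\times g}$ at the odd primes. Then (\ref{integral}) is a positive multiple of
\begin{equation}\label{Kintegral}
\int_K\ \sum_{M\in\ZZ[1/2]^{N\times g}}(k\varphi_{\mm})(M)\,H(k)(MX)\,e^{\pi i\,\tr(M\tau M^t)}\,dk .
\end{equation}
The integrand equals $\pm\Theta_{k\mm}(H(k))$ and depends only on $WkJ$. To find these double cosets, note that a row of $k$ has norm $1$. So its reduction modulo $2$ has weight $1$ or $5$.

For $N=5$ the vector of weight $5$ is not orthogonal to any vector of odd weight. Hence $K=WK[2]$. So $H(1)\neq0$, and (\ref{Kintegral}) is non-zero by Proposition \ref{genus2}.

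For $N=7$ let $\varepsilon_1,\ldots,\varepsilon_7$ be the standard basis and $\mathbf 1$ its sum. Label the $28$ vectors of weight $1$ or $5$ by the pairs in $\{1,\ldots,8\}$:
$$
\varepsilon_{i8}=\varepsilon_i,\qquad\varepsilon_{ij}=\mathbf 1+\varepsilon_i+\varepsilon_j\qquad(i,j\leq7).
$$
Two of them are orthogonal exactly when their labels share one element. So the rows of $k \bmod 2$ form one of the eight sets $A_i=\{\varepsilon_{ij}:j\neq i\}$, and this set determines $WkK[2]$. Right multiplication by $(67)$ interchanges $A_6$ and $A_7$ and fixes the other $A_i$. For $\mm=\mm_6$ we have $Z(\mathbf 1)=n_0$, and for $i,j\leq5$ we get
\begin{gather*}
Z(\varepsilon_{ij})=n_{ij},\qquad Z(\varepsilon_{i8})=n_{i6},\qquad Z(\varepsilon_{i6})=Z(\varepsilon_{i7})=n_i,\\
Z(\varepsilon_{68})=Z(\varepsilon_{78})=n_6,\qquad Z(\varepsilon_{67})=n_0 .
\end{gather*}
Up to order, $Z$ therefore sends $A_i$ to $\mm_i$ for $i\leq5$, $A_8$ to $\mm_6$, and both $A_6$ and $A_7$ to $\mm_0$.

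It follows that the double cosets have representatives $k_i$, with $i$ in a subset of $\{0,\ldots,6\}$, such that $k_i\mm_6=\mm_i$ for every configuration. Put $h_i={\rm vol}(Wk_iJ)\,H(k_i)$, and $h_i=0$ if the index $i$ does not occur. The $h_i$ are not all zero. By Lemma \ref{samechi} we may use the same $H$ for every configuration, and (\ref{Kintegral}) becomes $\sum_i\pm\Theta_{\mm_i}(h_i)$. By Proposition \ref{genus3} this is non-zero for some configuration.
\end{proof}

We now recall the criterion of Rallis and Yamana, see \cite{Yamana} and the summary in \cite[\S1]{GQT}. Let $\pi$ be an irreducible automorphic representation of the anisotropic group $\OO_N$, with complete standard $L$-function $L(s,\pi)$. Let $r$ be the smallest genus to which some form in $\pi$ lifts. If $r<g$, then $L(s,\pi)$ has a pole at $s=g-r+1/2$. If $r=g$, then $L(1/2,\pi)\neq0$.

If $\pi$ is tempered at all places, its local factors have no zeros or poles in ${\rm Re}(s)\geq1/2$, and the Euler product converges for ${\rm Re}(s)>1$. In that case $r<g$ is impossible. Moreover, the non-vanishing at $1/2$ is then not affected by omitting finitely many factors.

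\begin{corollary}\label{criterion}
Let $\pi$ be an everywhere tempered irreducible automorphic representation of $\SO_N$, unramified at the odd primes, with $\pi_\infty=\mathcal H_n$. Suppose that $\pi_2$ is the full representation induced from a character $\psi$ of a parabolic subgroup $P^0$. Extend $\psi$ to $P=P^0\times\{\pm1\}$ by $\psi(-1)=(-1)^n$. If $\psi=\chi$ on $P\cap J$ for one of the lists in Theorem \ref{lift}, then $L(1/2,\pi)\neq0$.
\end{corollary}
\begin{proof}
Extend $\pi$ to $\OO_N=\SO_N\times\{\pm1\}$ by letting $-1$ act as $(-1)^n$ at $2$ and $\infty$, and trivially elsewhere. The extension is automorphic, and its component at $2$ is ${\rm Ind}_P\psi$. This contains a non-zero function supported on $PJ$ that transforms by $\chi$ under $J$. Now apply Theorem \ref{lift} and the criterion.
\end{proof}

\section{The $L$-functions of Degree $6$ and Level One}\label{Six}
Following \cite{CR}, we say that a representation of ${\rm GL}(6)$ has weights $(w,3,1)$, for an odd $w\geq5$, if its infinitesimal character is $\{\pm w/2,\pm3/2,\pm1/2\}$. Level one means that it is unramified at all primes.

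\begin{theorem}\label{degree6}
Let $\Pi$ be a symplectic cuspidal automorphic representation of ${\rm GL}(6)$ over $\QQ$ of level one and weights $(w,3,1)$. Then $L(1/2,\Pi)\neq0$ if and only if the root number of $\Pi$ is $+1$, that is, if and only if $w\equiv1\bmod4$.
\end{theorem}
\begin{proof}
Write $w=2n+5$. The root number is $i^{w+1}i^4i^2=(-1)^n$, so we have to prove the non-vanishing for even $n$.

The group $\SO_7$ is split at all primes. By the multiplicity formula \cite{Taibi}, see also \cite{CR}, it has an automorphic representation $\pi$, unramified at all primes, with the Satake parameters of $\Pi$ and with $\pi_\infty=\mathcal H_n$. It is tempered by \cite{Caraiani}. A unitary unramified principal series of a split adjoint group is irreducible \cite{Keys}. So $\pi_2$ is the full representation induced from an unramified character $\psi$ of any given Borel subgroup $P^0$. As $n$ is even, $\psi$ is trivial on $P\cap K$. By Corollary \ref{criterion} it suffices to find $P^0$ such that $\chi$ is trivial on $P\cap J$.

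We compute $\chi$ from configuration VII, where
$$
\mm_6=(cab,\,caa,\,bcb,\,acb,\,bab,\,oob,\,oob).
$$
The columns of $\mu$ and the first two columns of $\nu$ are
\begin{gather*}
\mu^1=1100011,\qquad\mu^2=0011011,\qquad\mu^3=0,\\
\nu^1=0010111,\qquad\nu^2=0000011 .
\end{gather*}
Modulo $2$ they satisfy
\begin{equation}\label{orthogonal}
\mu^1\cdot\nu^1=\mu^1\cdot\nu^2=\mu^2\cdot\nu^2=0 .
\end{equation}
The vectors $\mu^1,\mu^2$ and $1010110$ span a simplex code $C\subset\FF_2^7$, in which all non-zero words have weight $4$. Such a code is stable under a $7$-cycle. This cycle splits $\ZZ_2^7$ into summands of ranks $1,3,3$, and one of them, say $U$, reduces to $C$. The eigenvalues on $U$ are $\zeta,\zeta^2,\zeta^4$ for a primitive seventh root of unity $\zeta$. No two of them have product $1$, so $U$ is totally isotropic.

Choose direct summands $U_1\subset U_2\subset U$ that lift $\langle\mu^1\rangle\subset\langle\mu^1,\mu^2\rangle$, and let $P^0$ be the stabilizer of this flag. The transposition $(67)$ changes the word $1010110$ in just two places, so it does not preserve $C$. Hence $P\cap J\subset K[2]$. If $1+2Y$ lies in $P\cap K[2]$, then $Y$ preserves the flag. Modulo $2$ we thus have $Y\mu^1\in\langle\mu^1\rangle$ and $Y\mu^2\in\langle\mu^1,\mu^2\rangle$. By (\ref{Y}) and (\ref{orthogonal}),
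$$
\tr(\mu^tY\nu)\equiv(Y\mu^1)\cdot\nu^1+(Y\mu^2)\cdot\nu^2\equiv0\pmod2 .
$$
So $\chi$ is trivial on $P\cap J$.
\end{proof}

\section{Siegel Modular Forms of Paramodular Level $2$}
We normalize the spinor $L$-function $L(s,F)$ so that its center is $s=1/2$.

\begin{theorem}\label{degree4}
Let $F$ be a cuspidal new eigenform of genus $2$, scalar weight $k\geq3$ and paramodular level $2$ that is not a Saito--Kurokawa lift. Then $L(1/2,F)\neq0$ if and only if the root number of $F$ is $+1$.
\end{theorem}
\begin{proof}
We first recall the transfer to $\SO_5$. The form $F$ is of general type \cite{Schmidt}, and hence tempered \cite{Caraiani}. Its component at $2$ is therefore of type IIa in the notation of \cite{RS}. Its parameter is $\rho\oplus\rho^{-1}\oplus(\rho'\otimes{\rm sp}(2))$, with $\rho,\rho'$ unramified and unitary and $\rho'^2=1$. The local root numbers at $2$ and $\infty$ are $-\rho'(2)$ and $(-1)^k$. Put $n=k-3$. We have to prove the non-vanishing under the assumption
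$$
\rho'(2)=(-1)^n .
$$

The group $\SO_5$ is the inner form of ${\rm PGSp}(4)$ ramified at $2$ and $\infty$. By \cite{RW}, see also \cite{DPRT}, it has an automorphic representation $\pi$ with $\pi_\infty=\mathcal H_n$ and with the same parameters as $F$ at all primes. Let $P^0\subset\SO_5(\QQ_2)$ be the stabilizer of the isotropic line through
$$
p=(1,1,1,\sqrt{-7},2).
$$
Its Levi factor is $\QQ_2^\times\times D^\times/\QQ_2^\times$, with $D$ the quaternion division algebra over $\QQ_2$. The representation $\pi_2$ is the full representation induced from $\psi=\rho\otimes(\rho'\circ{\rm Nrd})$, see \cite{GT,RW}.

Let ${\rm sn}$ be the character of $\OO_5(\QQ_2)$ that sends the reflection in a vector $x$ to $(-1)^{{\rm ord}_2(x\cdot x)}$. On $D^\times/\QQ_2^\times$ the spinor norm is the reduced norm, and ${\rm sn}(-1)=1$. So the character of Corollary \ref{criterion} satisfies
$$
\psi=(\det\cdot\,{\rm sn})^n\qquad\text{on }P\cap K .
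$$
We claim that ${\rm sn}$ is trivial on $K[2]$. Let $\gamma\in K[2]$ and let $\varepsilon_1$ be the first basis vector. The vectors $(\gamma\varepsilon_1\pm\varepsilon_1)/2$ are integral and their norms add up to $1$. So one of them has unit norm. The reflection in it lies in $K[2]$ and sends $\gamma\varepsilon_1$ to $\pm\varepsilon_1$. By induction on the rank, $K[2]$ is generated by reflections in vectors of unit norm. This proves the claim.

Take $\mm=(aa,aa,aa,ba,ab)$ for even $n$ and $\mm=(aa,aa,aa,ba,ao)$ for odd $n$. The group $\mathfrak S_{\mm}=\mathfrak S_3$ fixes $p$, so $P\cap J=(P\cap K[2])\,\mathfrak S_3$. A transposition is a reflection in a vector of norm $2$. Hence both $\psi$ and $\chi$ are trivial on $\mathfrak S_3$. It remains to show that $\chi=\det^n$ on $P\cap K[2]$.

For even $n$ this is clear, since $\mu=0$. For odd $n$ we have
$$
\chi(1+2Y)=(-1)^{Y_{55}},\qquad\det(1+2Y)=(-1)^{\tr\,Y}.
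$$
If $1+2Y\in P$, then $Y$ has the eigenvector $(1,1,1,1,0)$ modulo $2$. By (\ref{Y}) this implies that $Y_{ii}+Y_{i5} \bmod 2$ is the same for $i=1,\ldots,4$. Summing over these $i$ and using (\ref{Y}) again, we get
$$
\sum_{i\leq4}Y_{ii}\equiv\sum_{i\leq4}Y_{i5}\equiv0\pmod2 .
$$
So $\tr\,Y\equiv Y_{55} \bmod 2$, and Corollary \ref{criterion} applies.
\end{proof}

\end{document}
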